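\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Stable solutions of semilinear equations in Lipschitz domains: the critical dimension is four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\newtheorem{cor}[theo]{Corollary}
\def\R{\mathbb{R}}

\begin{document}
\maketitle

\section{Introduction}

This paper determines the dimensions in which the stable solutions of
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
-\Delta u=f(u)&\mbox{in }\Omega\subset\R^n,\\
u=0&\mbox{on }\partial\Omega
\end{array}\right.
\end{equation}
satisfy an a priori bound, when $f$ is nonnegative and nondecreasing and $\Omega$ is only assumed to be Lipschitz.

We first recall what is known for smooth domains. The problem goes back to Joseph and Lundgren \cite{JL} and to Crandall and Rabinowitz \cite{CR}. For $n\geq10$ the function $-2\log|x|$ is an unbounded stable solution in the unit ball, and Brezis \cite{B} asked whether extremal solutions are always bounded when $n\leq9$. For convex $f$ this was proved by Nedev \cite{N} for $n\leq 3$ and by Villegas \cite{Vi} for $n=4$. Cabr\'e \cite{C} treated general $f$ in convex domains for $n\leq4$. The optimal range was reached by Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS}. For $n\leq9$ they prove an interior H\"older estimate for all $f\geq0$, and a global one when $f$ is also nondecreasing and convex and $\partial\Omega$ is $C^3$. Erneta \cite{E} lowered the regularity of the boundary to $C^{1,1}$. See also the recent preprint \cite{Pre} on boundary regularity without convexity.

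The boundary arguments of \cite{CFRS,E} compare $\Omega$, at small scales, with a half-space. A Lipschitz domain does not become flatter under dilations, and this leaves open the question whether the threshold $n\leq9$ survives in such domains. We show that it does not. More precisely, the estimate
\begin{equation}\label{main}
\|u\|_{L^\infty(\Omega)}\leq C(\Omega)\,\|u\|_{L^1(\Omega)}
\end{equation}
holds for all bounded Lipschitz domains, all nonnegative nondecreasing $f\in C^1$ and all bounded stable solutions \emph{if and only if $n\leq4$}.

For $n\leq4$ we obtain in fact a H\"older estimate up to the boundary, whatever the Lipschitz constant (Theorem \ref{holder}). In particular the extremal solution is bounded, with no convexity assumption on $f$ or on $\Omega$. The proof uses a blow-up and a logarithmic cut-off for the quotient of a derivative of $u$ by a principal eigenfunction. This device comes from Berestycki, Caffarelli and Nirenberg \cite{BCN} and Ambrosio and Cabr\'e \cite{AC}. Dupaigne and Farina \cite{DF1} applied it to entire stable solutions in dimension at most four; for half-spaces and epigraphs see \cite{DF2}.

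For $5\leq n\leq9$ we construct a bounded Lipschitz domain and a smooth, positive, nondecreasing $f$ of power growth for which (\ref{eq}) has a stable solution
$$u\in H^1_0(\Omega)\cap C^\infty(\Omega),\qquad u\notin L^\infty(\Omega),$$
which is a limit of bounded stable solutions (Theorem \ref{example}). The domain contains a nested sequence of thin, nearly vertical tubes with a narrow lateral opening. In each tube the equation has a low state and a high state, and the transition between them is held in place by the transition in the preceding tube. Narrow openings have been used to create stable states since Matano \cite{Ma}. The parameters are selected by a monotonicity argument in the spirit of Struwe \cite{S}.

The nonlinearity of the example is not convex, and we do not claim that the solution is minimal. Thus the example does not decide the boundedness of extremal solutions in Lipschitz domains for $5\leq n\leq 9$.

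\section{Assumptions on $f$ and $\Omega$}

We write $x=(x',x_n)\in\R^{n-1}\times\R$, with $n\geq2$, and $d(x)={\rm dist}(x,\partial\Omega)$. Our hypotheses are:
\begin{itemize}
\item[(H1)] $f\in C^1([0,\infty))$ is nonnegative and nondecreasing.
\item[(H2)] $\Omega$ is a bounded domain, and there are $L,\bar r>0$ with the following property. For each point of $\partial\Omega$, in suitable orthonormal coordinates centered at that point, $\Omega\cap B_{\bar r}=\{x_n>\gamma(x')\}\cap B_{\bar r}$ for an $L$-Lipschitz function $\gamma$.
\end{itemize}

\begin{defi}
A solution $u\in H^1_0(\Omega)\cap C^2(\Omega)$ of (\ref{eq}) is stable if
$${\cal Q}(\xi):=\int_\Omega|\nabla\xi|^2-f'(u)\xi^2\geq0\qquad\mbox{for all }\xi\in C_c^\infty(\Omega).$$
\end{defi}

The main result that we quote is the interior estimate, \cite[Theorem 1.2]{CFRS}.

\begin{theo}\label{interior}
Let $n\leq9$. There are $\alpha_1\in(0,1)$ and $C$, depending only on $n$, such that every stable $C^2$ solution of $-\Delta u=f(u)$ in $B_r$, with $f\geq0$ locally Lipschitz, satisfies
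$$\|u\|_{L^\infty(B_{r/2})}+r^{\alpha_1}[u]_{C^{\alpha_1}(B_{r/2})}\leq Cr^{-n}\|u\|_{L^1(B_r)}.$$
\end{theo}

We also need three standard facts. The first follows from the barriers $|x|^{\alpha_0}\psi(x/|x|)$ attached to an exterior cone. They are due to Miller \cite{Mi}; see \cite[Section 3]{BD} for their use with a bounded right hand side.

\begin{prop}\label{cone}
There are $\alpha_0\in(0,1)$ and $C$, depending on $n,L$, with the following property. In the coordinates of (H2), let $r\leq\bar r$ and let $u$ be continuous on $\overline{\Omega\cap B_r}$. Suppose that $0\leq u\leq S$ and $0\leq-\Delta u\leq S'$ in $\Omega\cap B_r$, and that $u=0$ on $\partial\Omega\cap B_r$. Then $u(x)\leq C(S+S'r^2)(|x|/r)^{\alpha_0}$.
\end{prop}

In particular bounded solutions of (\ref{eq}) are continuous on $\overline\Omega$ and are $O(d^{\alpha_0})$.

The second fact is Rellich's identity in Lipschitz domains. It follows from the $L^2$ regularity theory for harmonic functions \cite{JK,Ve} after subtracting a Newtonian potential.

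\begin{prop}\label{rellich}
If $u\in H^1_0(\Omega)$ and $\Delta u\in L^\infty(\Omega)$, then $\partial_\nu u\in L^2(\partial\Omega)$, Green's formula holds, and for every smooth vector field $X$
$$\int_{\partial\Omega}(X\cdot\nu)(\partial_\nu u)^2=\int_\Omega2(X\cdot\nabla u)\Delta u+2DX(\nabla u,\nabla u)-|\nabla u|^2{\rm div}X.$$
\end{prop}

The third concerns sub and supersolutions. For us these are continuous functions satisfying the corresponding inequality in the sense of distributions. We use freely the usual pasting rule: if $v$ is a supersolution in $\Omega$, if $w$ is one in an open subset $U$, and if $w\geq v$ on $\partial U\cap\Omega$, then $\min(v,w)$, extended by $v$ outside $U$, is a supersolution. The symmetric rule holds for subsolutions.

\begin{prop}\label{iteration}
Assume (H1) and (H2). Let $0\leq\underline u\leq\overline u$ be a subsolution and a supersolution in $C(\overline\Omega)$, with $\underline u=0$ on $\partial\Omega$. Then (\ref{eq}) has a smallest solution $u\geq\underline u$, and $u$ lies below every supersolution which is above $\underline u$. If $u\not\equiv\underline u$, then $u$ is stable.
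\end{prop}
{\em Proof.} The first assertions follow by monotone iteration from $\underline u$. If $u\not\equiv\underline u$, the superharmonic function $u-\underline u$ is positive in $\Omega$. Were $u$ unstable, $-\Delta-f'(u)$ would have a negative first eigenvalue in some smooth $U\subset\subset\Omega$, with eigenfunction $\psi>0$. For small $\varepsilon>0$, the function $u-\varepsilon\psi$, extended by $u$, would be a supersolution above $\underline u$. This contradicts minimality. \hfill$\Box$

\section{H\"older estimate in dimension at most four}

\begin{theo}\label{holder}
Let $n\leq4$ and assume (H1) and (H2). There are $\alpha,\varepsilon_0>0$ depending only on $n,L$, and $C$ depending only on $n,L,\bar r$, such that every bounded stable solution of (\ref{eq}) satisfies
$$\|u\|_{C^\alpha(\overline\Omega)}\leq C\int_{\{d>\varepsilon_0\bar r/2\}}u.$$
\end{theo}

\subsection{Two integral inequalities}

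In this subsection $n$ is arbitrary, $u$ is a bounded solution, and we use the coordinates of (H2).

\begin{prop}\label{energy}
For $2r\leq\bar r$,
$$\int_{\Omega\cap B_r}|\nabla u|^2\leq C(n,L)\,r^{n-2}\sup_{\Omega\cap B_{2r}}u^2.$$
\end{prop}
{\em Proof.} By scaling we take $r=1$. Let $S=\sup_{\Omega\cap B_2}u$. Choose $\zeta\in C_c^\infty(B_2)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_1$, and set
$$J=\int_\Omega\big(|\nabla u|^2+uf(u)\big)\zeta^2.$$
By (H1), the primitive $F(t)=\int_0^tf$ satisfies $0\leq F(t)\leq tf(t)$. We apply Proposition \ref{rellich} with $X=-\zeta^4e_n$ and integrate the term $2\zeta^4\partial_nF(u)$ by parts. Since $-\nu_n\geq(1+L^2)^{-1/2}$, this gives
$$\int_{\partial\Omega}(\partial_\nu u)^2\zeta^4\leq C\int_\Omega\big(|\nabla u|^2+F(u)\big)\zeta^3\leq CJ.$$
By Green's formula and the Cauchy--Schwarz inequality,
$$\int_\Omega f(u)\zeta^2=\int_\Omega\nabla u\cdot\nabla\zeta^2-\int_{\partial\Omega}\zeta^2\partial_\nu u\leq C\sqrt J.$$
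Testing the equation with $u\zeta^2$ gives $\int|\nabla u|^2\zeta^2\leq2\int uf(u)\zeta^2+CS^2$. Hence $J\leq CS\sqrt J+CS^2$, and so $J\leq CS^2$. \hfill$\Box$

\medskip
Suppose now that $u$ is stable, and let $\varphi>0$ be the principal Dirichlet eigenfunction of $-\Delta-f'(u)$ in $\Omega$. Its eigenvalue is nonnegative, so
\begin{equation}\label{phi}
-\Delta\varphi\geq f'(u)\varphi\geq0.
\end{equation}
Let $\Gamma=\{e\in\R^n:\ e\cdot e_n>L|e'|\}$.

\begin{prop}\label{quotient}
Let $e\in\Gamma$ be a unit vector and let $w=\max(-\partial_eu,0)$. For every Lipschitz function $\zeta$ with compact support in $B_{\bar r}$,
$$\int_\Omega\varphi^2\Big|\nabla\Big(\frac{w\zeta}{\varphi}\Big)\Big|^2\leq\int_\Omega w^2|\nabla\zeta|^2.$$
\end{prop}
{\em Proof.} For small $h>0$, the translate $u_h=u(\cdot+he)$ is defined and nonnegative on the part of $\Omega$ near the support of $\zeta$. The function $w_h=(u-u_h)^+/h$ lies between $0$ and $u/h$, so $w_h\zeta\in H^1_0(\Omega)$. Testing the equation of $u-u_h$ with $w_h\zeta^2$, we get
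$$\int_\Omega|\nabla(w_h\zeta)|^2=\int_\Omega V_hw_h^2\zeta^2+\int_\Omega w_h^2|\nabla\zeta|^2,$$
where $V_h=\int_0^1f'(tu+(1-t)u_h)\,dt$. As $h\to0$, on the support of $\zeta$ we have $V_h\to f'(u)$ uniformly and $w_h\to w$ in $L^2$. Hence $w\zeta\in H^1_0(\Omega)$ and ${\cal Q}(w\zeta)\leq\int w^2|\nabla\zeta|^2$.

Picone's identity and (\ref{phi}) give ${\cal Q}(\xi)\geq\int\varphi^2|\nabla(\xi/\varphi)|^2$ for $\xi\in C_c^\infty(\Omega)$. By Fatou's lemma this extends to $\xi\in H^1_0(\Omega)$, and we take $\xi=w\zeta$. \hfill$\Box$

\subsection{Blow-up and conclusion}

{\em Proof of Theorem \ref{holder}.} We may assume $u>0$. For $\alpha<\alpha_0$ the function $u/d^\alpha$ attains its maximum in $\Omega$. We claim that, for some $\alpha<\min(\alpha_0,\alpha_1)$ and $\varepsilon_0>0$ depending only on $n,L$, every maximum point satisfies $d\geq\varepsilon_0\bar r$.

Granting this, Theorem \ref{interior} at a maximum point gives
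$$u\leq Cd^\alpha\int_{\{d>\varepsilon_0\bar r/2\}}u\qquad\mbox{in }\Omega.$$
Together with Theorem \ref{interior} in the balls $B_{d(x)}(x)$, this is the required estimate.

If the claim is false, there are solutions $u_k$, with their own domains and nonlinearities, such that $u_k/d^{1/k}$ is maximal at a point $x_k$ with $d(x_k)/\bar r_k\to0$.

\medskip
{\em Step 1: normalization.} After a dilation and a multiplication of $u_k$ by a constant, we have $d(x_k)=u_k(x_k)=1$, $u_k\leq d^{1/k}$ and $\bar r_k\to\infty$. By Theorem \ref{interior}, $u_k\geq1/2$ in some ball $B_c(x_k)$ with $c=c(n)$. Since the nonlinearity is nondecreasing, comparison with a paraboloid shows that its value at $1/2$ is at most $2n/c^2$.

Among the points where $u_k\geq1/2$, choose one closest to the boundary. Its distance $\rho_k$ is at most $1$. We place the origin at a nearest boundary point, use the coordinates of (H2), and dilate by $1/\rho_k$. We obtain stable solutions of $-\Delta v_k=f_k(v_k)$ in domains $\Omega_k$, and points $y_k$ with $|y_k|=d(y_k)=1$, such that
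$$v_k\leq d^{1/k},\qquad v_k(y_k)\geq\tfrac12,\qquad v_k\leq\tfrac12\ \mbox{ and }\ f_k(v_k)\leq C\quad\mbox{on }\{d<1\}.$$
Proposition \ref{cone} gives $v_k\leq Cd^{\alpha_0}$ on $\{d<1\}$.

Along a subsequence, $\Omega_k$ converges locally to the epigraph $\Omega_\infty$ of an $L$-Lipschitz function. The $v_k$, extended by zero, converge locally uniformly to a function $v$ with
$$0\leq v\leq1,\qquad v\not\equiv0,\qquad v=0\mbox{ on }\partial\Omega_\infty.$$
The $v_k$ are superharmonic, so the masses of $\Delta v_k$ are locally bounded in $\Omega_\infty$. An integration by parts then shows that $\nabla v_k\to\nabla v$ in $L^2_{loc}(\Omega_\infty)$.

\medskip
{\em Step 2: $v$ is nondecreasing in every direction $e\in\Gamma$.} Let $w_k,\varphi_k$ be associated with $v_k$ as in Proposition \ref{quotient}, and let $\tau_k=w_k/\varphi_k$. Since $n\leq4$, Proposition \ref{energy} gives
$$\int_{\Omega_k\cap B_t}w_k^2\leq Ct^{2+2/k}\qquad\mbox{for }1\leq t\leq\bar r_k/2.$$
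Take $\zeta$ equal to $1$ in $B_{\sqrt R}$, to $2\log(R/|x|)/\log R$ in $B_R\setminus B_{\sqrt R}$, and to $0$ outside $B_R$. Summing over dyadic annuli, we find $\int w_k^2|\nabla\zeta|^2\leq CR^{2/k}/\log R$. Letting first $k\to\infty$ and then $R\to\infty$, we get
\begin{equation}\label{small}
\int_U\varphi_k^2|\nabla\tau_k|^2\to0\qquad\mbox{for every smooth domain }U\subset\subset\Omega_\infty.
\end{equation}

Every line in the direction $e$ meets $\partial\Omega_\infty$, so $\partial_ev>0$ on a set of positive measure. Hence, if $U$ is large enough, $|\{\tau_k=0\}\cap U|\geq c>0$ for large $k$. Normalize $\int_U\varphi_k=1$. By (\ref{phi}) and the weak Harnack inequality, $\varphi_k\geq c_U>0$ in $U$. Then (\ref{small}) and Poincar\'e's inequality give $\tau_k\to0$ in $L^2(U)$, and
$$\Big(\int_U\sqrt{w_k}\Big)^2\leq\int_U\tau_k\int_U\varphi_k\to0.$$
Thus $\partial_ev\geq0$, and $w_k\to0$ in $L^2_{loc}(\Omega_\infty)$.

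\medskip
{\em Step 3: $v$ is strictly increasing in $x_n$.} Take $e=e_n$ and $0\leq\xi\in C_c^\infty(U)$. By (\ref{phi}),
$$\int f_k'(v_k)w_k\xi\leq\int\nabla\varphi_k\cdot\nabla(\tau_k\xi)=\int\nabla\log\varphi_k\cdot(\xi\varphi_k\nabla\tau_k+w_k\nabla\xi).$$
Since $\varphi_k$ is positive and superharmonic, $\nabla\log\varphi_k$ is bounded in $L^2_{loc}$. So the right hand side tends to $0$. Now
$$-\Delta\partial_nv_k=f_k'(v_k)\partial_nv_k\geq-f_k'(v_k)w_k.$$
Therefore $\partial_nv$ is superharmonic. Being nonnegative and nonzero, it has a positive lower bound on each compact set.

\medskip
{\em Step 4: $v$ is harmonic.} Fix $x\in\Omega_\infty$ and let $t=v(x+e_n)>v(x)$. By Steps 2 and 3, $v>t$ in the cone $x+2e_n+\Gamma$, which contains closed balls of any radius $R$. In such a ball $-\Delta v_k\geq f_k(t)$ for large $k$, whence $\limsup f_k(t)\leq2n/R^2$. So $f_k(t)\to0$. Near $x$ we have $0\leq-\Delta v_k\leq f_k(t)$, and $v$ is harmonic there.

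Proposition \ref{cone}, applied to $v$ with $r\to\infty$, now gives $v\equiv0$, a contradiction. \hfill$\Box$

\medskip
Suppose in addition that $f(0)>0$ and $f(t)/t\to\infty$ as $t\to\infty$. Let $\lambda^*\in(0,\infty)$ be the supremum of the $\lambda$ for which (\ref{eq}), with $\lambda f$ in place of $f$, has a bounded solution. The extremal solution $u^*$ is the increasing limit of the minimal solutions $u_\lambda$ as $\lambda\uparrow\lambda^*$.

\begin{cor}
If $n\leq4$, then $u^*\in C^\alpha(\overline\Omega)$ in every bounded Lipschitz domain.
\end{cor}
{\em Proof.} The $u_\lambda$ are stable by Proposition \ref{iteration}. Testing with the first eigenfunction $\varphi_1$ of $-\Delta$ and using the superlinearity of $f$, we get $\int u_\lambda\varphi_1\leq C$ for $\lambda\geq\lambda^*/2$. Theorem \ref{holder} concludes. \hfill$\Box$

\section{Barriers in thin tubes}

From now on $n\geq5$, $m=n-1$, and $B'_r$ denotes a ball of $\R^m$. The function $\omega(x')=(1+|x'|^2)^{-3/4}$ satisfies
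\begin{equation}\label{omega}
-\Delta\omega=\frac32\,\frac{m+(m-\frac72)|x'|^2}{(1+|x'|^2)^2}\,\omega\geq\frac34\,\frac{\omega}{1+|x'|^2}.
\end{equation}
Here lies the role of the dimension: we need a positive superharmonic function on $\R^{n-1}$ which decays faster than $1/|x'|$.

We fix a nondecreasing $g\in C^\infty(\R)$ with $g=0$ on $(-\infty,1]$, $g>0$ on $(1,\infty)$ and $g=1$ on $[2,\infty)$, and we set $G(t)=\int_0^tg$. The closed $\eta$-neighborhood of a set $\Sigma\subset\R^m$ is denoted by $\Sigma^\eta$.

\subsection{Local barriers}

In the next statement $\Sigma$ is the horizontal section of the wall of a tube. The function $\Phi$ will bring the solution down to the low state where the surrounding values are small. The function $P$ will keep it in the high state where they are larger.

\begin{prop}\label{local}
There are constants $\kappa>0$, $M\geq2$, $K\geq4(M+3)$, $R\geq4$, $H\geq1$ and $0<\eta_1<\eta<1/10$, with $6\omega\leq1/(8K)$ on $\partial B_R'$, and there is a compact set $\Sigma\subset\{1+2\eta\leq|x'|\leq2\}$, for which the following holds. Set
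$$\sigma=K^{-2},\qquad Q=B'_R\times(-H,H).$$
There are continuous functions $Y\geq0$ on $\R^m$, $\Phi$ on $\R^n$ and $P$ on $\overline Q$ such that:
\begin{itemize}
\item[(i)] $0\leq\Phi\leq\min(M-1,2M\omega)$. Moreover $\Phi\geq Y$ if $x_n\leq-H$, and $\Phi\leq1/2$ if $|x'|\geq1$ or $x_n\geq H$.
\item[(ii)] Let $O$ be an open set disjoint from $\Sigma\times(-\infty,H]$. If $\beta\in C(O)$ satisfies $\beta\leq1/4$ in $O$ and $\beta\leq(M+3)\sigma$ in $O\cap Q$, then
$$-\Delta\Phi\geq\kappa g(\Phi+\beta)\quad\mbox{in }O.$$
\item[(iii)] $-\Delta P\leq\kappa g(P-\sigma)$ and $P\leq\frac1{8K}+Y$ in $Q$, and $P>1$ at some point of $Q$. Moreover $P\leq\frac1{8K}$ if $|x'|=R$, and $P\leq0$ if $|x_n|=H$ or $x'\in\Sigma^{\eta_1}$.
\end{itemize}
\end{prop}

{\em Proof. Step 1: a critical coupling.} Let $\chi$ be the characteristic function of $B_1'$. For a bounded open set $D\supset B'_1$ and $0\leq b\leq1/2$, let
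$$\mu(b,D)=\inf\Big\{\frac{\int_D|\nabla y|^2}{2\int_D\chi G(y+b)}:\ y\in H^1_0(D),\ \int_D\chi G(y+b)>0\Big\}.$$
We have $G(y+b)\leq2^{q-1}|y|^q$ for every $q\geq1$. Taking $q=1$, we see that minimizing sequences are bounded in $H^1_0(D)$. Taking $2<q<2m/(m-2)$, we see that their norms, and hence the denominators, stay away from zero. By compactness the infimum is positive and attained. Since $G$ is strictly increasing where it is positive, $\mu(b,D)$ is strictly decreasing in $b$. Also $\mu(b,D)\leq\kappa_0:=\mu(0,B_1')$. We set $M=\kappa_0+2$.

\medskip
{\em Step 2: the section and the constants.} Let $\Sigma$ be the set of points of $\{1+2\eta\leq|x'|\leq2\}$ at distance at least $2\eta$ from the positive $x_1$-axis. For $R\geq4$ let $D=B'_R\setminus\Sigma$. Let $Y\in H^1_0(D)$ solve $-\Delta Y=\kappa_0\chi$, and extend it by zero. All the open sets used in this proof satisfy an exterior cone condition, so the solutions are continuous up to the boundary. Comparison with the Newtonian potential gives
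$$0\leq Y\leq\kappa_0\min(1,|x'|^{2-m})\leq2\kappa_0\omega.$$

Let $|z|=1$ and $S(t)=\sup_{B'_t(z)}Y$. For $100\eta\leq t\leq1$, the set $\Sigma$ occupies a fixed proportion of $B'_t(z)$. Since $-\Delta Y\leq\kappa_0$ in $\R^m$, the mean value inequality on balls of radius $2t$ gives $S(t)\leq(1-c)S(3t)+C\kappa_0t^2$. By iteration, $Y(z)\to0$ as $\eta\to0$, uniformly in $z$ and $R$. By the maximum principle we can therefore fix $\eta<1/10$ such that, for all $R\geq4$,
\begin{equation}\label{leak}
Y\leq1/4\quad\mbox{outside }B_1'.
\end{equation}

Let $h$ be harmonic in $B_R'\setminus\Sigma^\eta$, with $h=1$ on $\partial B_R'$ and $h=0$ on $\Sigma^\eta$. It is subharmonic in $B_R'$, and $h\geq1-((2+\eta)/|x'|)^{m-2}$. Harnack's inequality along the opening gives $h\geq h_0$ in $B_1'$, with $h_0\in(0,1)$ independent of $R$.

We now choose $K\geq4(M+3)$ so large that
$$b_1:=\frac{M+5}{K^2}<b_2:=\frac{h_0}{16K}.$$
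Next we choose $R$ such that $2M\omega\leq\sigma$ on $\partial B_R'$. This implies $6\omega\leq1/(8K)$ there. Finally we choose $\kappa$ with
$$\mu(b_2,D)<\kappa<\mu(b_1,D)\leq\kappa_0.$$

\medskip
{\em Step 3: the upper barrier.} Minimize
$$\int_{D\times(0,\infty)}\tfrac12|\nabla y|^2-\kappa\chi G(y+b_1)$$
among the $H^1$ functions which vanish on the lateral boundary and equal $Y$ on the base. Since $\kappa<\mu(b_1,D)$, the integral over each horizontal section is at least $c\int_D|\nabla y|^2$. So the functional is coercive. By exhaustion with finite cylinders it is also weakly lower semicontinuous.

A minimizer $\overline y$ solves $-\Delta\overline y=\kappa\chi g(\overline y+b_1)$, and $0\leq\overline y\leq Y$ by the maximum principle. Extended laterally by zero, it belongs to $L^2$ and satisfies $-\Delta\overline y\leq\kappa_0$. By the mean value inequality it tends to $0$ uniformly as $x_n\to\infty$.

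We translate $\overline y$ downwards, so that its base is at some height $-H_1<0$ and $\overline y(\cdot,0)\leq\sigma/2$. We extend it by $Y$ for $x_n\leq-H_1$. Since $\overline y\leq Y$, the extension satisfies
$$-\Delta\overline y\geq\kappa\chi g(\overline y+b_1)\quad\mbox{in }D\times\R.$$
For $|x'|\leq R$ define
$$I_0=\sigma+\overline y+\frac\sigma2e^{x_n/R}\cos\frac{x_1}R,\qquad
I=\left\{\begin{array}{ll}I_0&\mbox{if }x_n\leq0,\\ \min(I_0,2\sigma)&\mbox{if }x_n\geq0.\end{array}\right.$$
The last term of $I_0$ is harmonic and positive, and $I_0\leq2\sigma$ at $x_n=0$. So $I$ is continuous, and it is superharmonic in $D\times\R$. If $H>H_1$ is large, then $I=2\sigma$ for $x_n\geq H-1$. Let
$$\Phi=\min(I,2M\omega)\quad\mbox{for }|x'|<R,\qquad\Phi=2M\omega\quad\mbox{for }|x'|\geq R.$$
For $|x'|=R$ we have $I\geq\sigma\geq2M\omega$. Hence $\Phi$ is continuous, and it is superharmonic outside $\Sigma\times(-\infty,H]$. Property (i) follows from $I\leq Y+2\sigma$, from the bounds on $Y$, and from $\overline y=Y$ for $x_n\leq-H_1$.

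We check (ii). Where $|x'|\geq1$ or $x_n\geq0$ we have $\Phi+\beta<1$, and superharmonicity suffices. For $|x'|<1$ we have $\Phi=I$, because $2M\omega>M$ there. If moreover $x_n<-H_1$, then $-\Delta\Phi=\kappa_0\geq\kappa$. If instead $-H<x_n<0$, then
$$\Phi+\beta\leq\overline y+2\sigma+(M+3)\sigma=\overline y+b_1,$$
and (ii) follows from the inequality for $\overline y$.

\medskip
{\em Step 4: the lower barrier.} Since $\kappa>\mu(b_2,D)$, there is $y_0\in C_c^\infty(D)$ with $\frac12\int|\nabla y_0|^2<\kappa\int\chi G(y_0+b_2)$. Choose $\eta_1<\eta$ such that the support of $y_0$ lies in $D_1=B_R'\setminus\Sigma^{\eta_1}$. Multiplying $y_0$ by a cut-off in $x_n$, we see that for $H_2$ large the coercive functional
$$\int\tfrac12|\nabla y|^2-\kappa\chi G(y+b_2),\qquad y\in H^1_0\big(D_1\times(-H_2,H_2)\big),$$
has a negative minimum. A minimizer $\underline y$ is a nonzero solution of $-\Delta\underline y=\kappa\chi g(\underline y+b_2)$. Hence $0\leq\underline y\leq Y$, and $\underline y+b_2>1$ somewhere in $E=B_1'\times(-H_2,H_2)$. Extended by zero, it satisfies $-\Delta\underline y\leq\kappa{\bf 1}_Eg(\underline y+b_2)$ in $\R^n$.

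Define $\varepsilon$ by $\varepsilon\cosh(H_2/R)=b_2/2$, and set
$$P=\frac h{8K}+\underline y-\varepsilon\cosh\frac{x_n}R\cos\frac{x_1}R.$$
In $E$ we have $h/(8K)\geq2b_2$, and $\sigma\leq b_2/2$. Thus $P-\sigma\geq\underline y+b_2$ in $E$. This gives the differential inequality in (iii), and a point where $P>1$. The other assertions of (iii) are immediate once $H>H_2$ is so large that $\varepsilon\cosh(H/R)\cos1\geq1$. \hfill$\Box$

\subsection{Interaction between the scales}

The objects of Proposition \ref{local} are now fixed. We introduce a large integer $N$ and set
$$\theta=\frac2N,\qquad\delta=\frac1{3N},\qquad r_j=\theta^j,\qquad A_j=K^j,$$
$$g_j(t,s)=\kappa A_jr_j^{-2}g\Big(\frac t{A_j}+s\Big).$$
Unless stated otherwise, constants do not depend on $N$ or on the indices $j,k$.

The next proposition says that the effect of a new tube on all the larger scales is compensated by very small shifts of the thresholds $s$.

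\begin{prop}\label{absorb}
If $N$ is large enough, the following holds for all $k\geq0$ and $a\in\R^m$. Let $Z(x)=A_{k+1}\omega((x'-a)/r_{k+1})$ and $m_j=\frac23\sigma\delta^{k+1-j}$. For all $x$, all real $t,s_1,\dots,s_k$ and all $0\leq z\leq3MZ(x)$,
$$\sum_{j=1}^kg_j(t+z,s_j)\leq\sum_{j=1}^kg_j(t,s_j+m_j)-\sigma\Delta Z(x).$$
\end{prop}
{\em Proof.} Let $\rho=|x'-a|/r_{k+1}$ and $i=k+1-j\geq1$. We have
$$g_j(t+z,s_j)-g_j(t,s_j+m_j)\leq Cr_j^{-2}(z-A_jm_j)^+.$$
The right hand side vanishes unless $3MZ>A_jm_j$. In that case $1+\rho^2\leq C(K/\delta)^{4i/3}$. Since $\delta=\theta/6$ and $r_j^{-2}=\theta^{2i}r_{k+1}^{-2}$, the right hand side is always at most
$$C\Big((6K)^{4/3}\theta^{2/3}\Big)^i\frac{Z}{r_{k+1}^2(1+\rho^2)}.$$
The sum over $i\geq1$ of the coefficients tends to $0$ with $\theta$, and (\ref{omega}) concludes. \hfill$\Box$

\section{Existence of an unbounded stable solution}

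\begin{theo}\label{example}
Let $5\leq n\leq9$. There exist a bounded Lipschitz domain $\Omega\subset\R^n$ and a positive nondecreasing $f\in C^\infty([0,\infty))$, comparable to $(1+t)^p$ for some $p>1$, such that (\ref{eq}) has an unbounded stable solution $u\in H^1_0(\Omega)\cap C^\infty(\Omega)$.

Moreover $u$ is the locally uniform limit of bounded stable solutions $U_k$ in the same domain $\Omega$. Their nonlinearities satisfy (H1), and the sequence $(U_k)$ is bounded in $H^1_0(\Omega)$. In particular (\ref{main}) fails in $\Omega$.
\end{theo}

We add the tubes one at a time. A \emph{configuration of order $k$} consists of the following data.
\begin{itemize}
\item A domain $\Omega_k=\{|x'|<1,\ \gamma_k(x')<x_n<2\}$, with $\gamma_k<2$ smooth and equal to $-2$ outside $B'_{1/2}$.
\item For $1\leq j\leq k$, intervals $I_j^k=[s_j^-,s_j^+]\subset[-\sigma,\sigma]$ of length $2\sigma\delta^{k+1-j}$.
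\item Solutions $0\leq u_k^-\leq u_k^+\leq MA_k$, vanishing on $\partial\Omega_k$, of
$$-\Delta u_k^\pm=c_0+\sum_{j=1}^kg_j(u_k^\pm,s_j^\pm)\quad\mbox{in }\Omega_k.$$
\item A point $a_k\in\R^m$ and heights $\ell_k,p_k,q_k$, with $\gamma_k=\ell_k$ on $B'_{\eta r_k}(a_k)\subset B'_{1/2}$.
\end{itemize}
We require that
\begin{equation}\label{heights}
\ell_k+r_k\leq p_k\leq q_k,\qquad q_k-p_k\leq\Lambda r_k,\qquad q_k-\ell_k\leq2\Lambda r_k/\theta,
\end{equation}
\begin{equation}\label{contrast}
u_k^-(a_k,p_k)\geq A_k/2,\qquad u_k^+\leq(M+1)A_{k-1}\quad\mbox{for }x_n\geq q_k.
\end{equation}

Here $\Lambda=2(T+1)$, where $T\geq1$ is fixed so large that the Newtonian potential in $\R^n$ of $\kappa{\bf 1}_{B_1'\times(-\infty,0)}$ is at most $1/(2K)$ on $\{x_n\geq T\}$. This is possible because that potential is $O(T^{3-n})$ there.

The constant $c_0$ comes from the configuration of order $0$. We take $\gamma_0=\ell_0=-2$, $a_0=0$ and $p_0=0$. We let $u_0^\pm=u_0$ solve $-\Delta u_0=c_0$ in $\Omega_0$, with $c_0$ chosen so that $\max u_0=u_0(0)=1$. Then (\ref{contrast}) holds for some $q_0\in(0,2)$ independent of $N$.

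\begin{prop}\label{induction}
For $N$ large there are configurations of all orders with the following properties. Set
$$Z_{k+1}(x)=A_{k+1}\,\omega\Big(\frac{x'-a_k}{r_{k+1}}\Big),\qquad z_k=(u_k^--6Z_{k+1})^+.$$
\begin{itemize}
\item[(a)] The $\gamma_k$ are uniformly Lipschitz, with a constant depending on $N$. We have $\gamma_{k+1}\geq\gamma_k$, with equality outside $B'_{3r_{k+1}}(a_k)$, and $|a_{k+1}-a_k|<r_{k+1}$.
\item[(b)] For $j\leq k$, the interval $I_j^{k+1}$ lies in the middle third $J_j$ of $I_j^k$.
\item[(c)] The function $z_k$ vanishes for $|x'-a_k|\leq3r_{k+1}$. If $s_j\in J_j$ for $j\leq k$, then $-\Delta z_k\leq c_0+\sum_{j\leq k}g_j(z_k,s_j)$ in $\Omega_k$.
\item[(d)] $z_k\leq u_{k+1}^-\leq u_{k+1}^+\leq u_k^++3MZ_{k+1}$ in $\Omega_{k+1}$.
\item[(e)] $u_k^-\geq A_k/4$ in the ball of center $(a_k,p_k)$ and radius $c_1r_k$, where $c_1\in(0,\eta)$ is independent of $k$ and $N$.
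\end{itemize}
\end{prop}

{\em Proof.} Suppose that the configuration of order $k$ is given. We write $r=r_{k+1}$, $A=A_{k+1}$, $Z=Z_{k+1}$ and $y'=(x'-a_k)/r$. The construction will give $q_{k+1}\leq q_k+(2H+T)r$. So, for $N$ large, all the heights that occur stay below $(q_0+2)/2$, away from the top of the cylinder.

The ball of center $(a_k,p_k)$ and radius $\eta r_k$ lies in $\Omega_k$. In it $0\leq u_k^-\leq MA_k$ and $|\Delta u_k^-|\leq(c_0+2\kappa)A_kr_k^{-2}$. The interior gradient estimate and (\ref{contrast}) give (e). We take $N$ so large that $(R+2H+1)\theta<c_1$.

\medskip
{\em Step 1: the new domain.} Let
$$\ell_{k+1}=p_k-(2H+1)r,\qquad t_k=q_k+2Hr.$$
Fix smooth functions $\chi_1,\chi_2$ with values in $[0,1]$, such that $\chi_1=1$ on $B'_{5/2}$, $\chi_1=0$ outside $B'_3$, $\chi_2=1$ on $\Sigma$ and $\chi_2=0$ outside $\Sigma^{\eta_1}$. Define
$$\gamma_{k+1}=\gamma_k+(\ell_{k+1}-\ell_k)\chi_1(y')+(t_k-\ell_{k+1})\chi_2(y').$$
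This adds a tube whose floor has height $\ell_{k+1}$ and whose wall rises to the height $t_k$. In particular $\gamma_{k+1}=\ell_{k+1}$ for $|y'|\leq1+\eta$.

The modification takes place where $\gamma_k$ is constant. By (\ref{heights}), its gradient is at most $C(t_k-\ell_k)/r\leq C\theta^{-2}$. So the Lipschitz constants are bounded independently of $k$.

Let $J_{k+1}=[-\sigma/3,\sigma/3]$. For $j\leq k+1$ let $s_j(\xi)$, $\xi\in[0,1]$, be the increasing affine parametrization of $J_j$. Set
$$F_\xi(t)=c_0+\sum_{j=1}^{k+1}g_j(t,s_j(\xi)).$$
We construct in $\Omega_{k+1}$ an ordered pair of sub and supersolutions which serves for all the $F_\xi$.

\medskip
{\em Step 2: the supersolution.} Let
$$\overline u=u_k^++\sigma Z+A\,\Phi\Big(y',\frac{x_n-q_k}r-H\Big).$$
By (i) of Proposition \ref{local}, $0\leq\overline u-u_k^+\leq3MZ$ and $\overline u\leq MA$. The number $m_j$ of Proposition \ref{absorb} is one third of the length of $I_j^k$, so $s_j(\xi)+m_j\leq s_j^+$. That proposition gives
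\begin{equation}\label{old}
c_0+\sum_{j=1}^kg_j(\overline u,s_j(\xi))\leq-\Delta(u_k^++\sigma Z).
\end{equation}

For the last term of $F_\xi$ we use (ii) with
$$\beta=\frac{u_k^++\sigma Z}A+s_{k+1}(\xi).$$
In the variables of $\Phi$, the domain $\Omega_{k+1}$ avoids $\Sigma\times(-\infty,H]$, and $Q$ lies in $\{x_n>q_k\}$. We have $\beta\leq M/K+2\sigma\leq1/4$ everywhere. By (\ref{contrast}), $\beta\leq(M+3)\sigma$ in $Q$. Adding the rescaled inequality (ii) to (\ref{old}), we obtain $-\Delta\overline u\geq F_\xi(\overline u)$. By (i) we also have
\begin{equation}\label{confined}
\overline u\leq\tfrac34A\qquad\mbox{if }|y'|\geq1\mbox{ or }x_n\geq t_k.
\end{equation}

\medskip
{\em Step 3: the subsolution.} Apply Proposition \ref{absorb} with $t=u_k^--6Z$, $z=6Z$ and the thresholds $s_j^-$. Since $\sigma\leq6$, it gives, for $s_j\in J_j$,
$$-\Delta(u_k^--6Z)\leq c_0+\sum_{j\leq k}g_j(u_k^--6Z,s_j).$$
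Zero is also a subsolution, and $6Z\geq A\geq u_k^-$ for $|y'|\leq3$. This proves (c).

Consider the box $Q^-=\{|y'|<R,\ p_k-2Hr<x_n<p_k\}$. By (e), $u_k^-\geq A_k/4$ on its closure. There the function
$$\tilde P=A\,P\Big(y',\frac{x_n-p_k}r+H\Big)$$
is a subsolution for every $F_\xi$, by (iii). On the two bases of $Q^-$ it is nonpositive. On the lateral boundary $6Z\leq A_k/8$, so $\tilde P\leq A_k/8\leq z_k$. Hence
$$\underline u=\max(z_k,\tilde P)\ \mbox{ in }Q^-,\qquad\underline u=z_k\ \mbox{ elsewhere}$$
is a subsolution. It vanishes on $\partial\Omega_{k+1}$: indeed $z_k$ does, and $\partial\Omega_{k+1}$ meets $\overline{Q^-}$ only where $y'\in\Sigma^{\eta_1}$. Moreover $\underline u>A$ somewhere in $Q^-\cap\Omega_{k+1}$.

Since $Q^-$ lies below the height $q_k$, (i) and (iii) give $\tilde P\leq A_k/8+AY(y')\leq\overline u$ in $Q^-$. Thus $\underline u\leq\overline u$.

\medskip
{\em Step 4: choice of the parameters.} Let $u_\xi$ be the smallest solution above $\underline u$ of the problem in $\Omega_{k+1}$ with nonlinearity $F_\xi$. By Proposition \ref{iteration}, $u_\xi\leq\overline u$ and $u_\xi$ is nondecreasing in $\xi$. So the height
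$$\pi(\xi)=\max\{x_n:\ u_\xi(x)\geq(1-\sigma)A\}$$
is nondecreasing in $\xi$. By Step 3 and (\ref{confined}), $\pi(\xi)\in[\ell_{k+1}+r,t_k]$, and the set in braces lies in $\{|y'|<1\}$.

Now $t_k-\ell_{k+1}\leq\Lambda r_k+(4H+1)r$. Divide $[0,1]$ into $N=2/\theta$ equal intervals. If $N$ is large, one of them, say $[\xi^-,\xi^+]$, satisfies
\begin{equation}\label{pigeon}
\pi(\xi^+)-\pi(\xi^-)\leq\frac\theta2\big(\Lambda r_k+(4H+1)r\big)\leq\Big(\frac\Lambda2+1\Big)r.
\end{equation}
We set
$$u_{k+1}^\pm=u_{\xi^\pm},\qquad I_j^{k+1}=[s_j(\xi^-),s_j(\xi^+)],\qquad q_{k+1}=\pi(\xi^+)+Tr,$$
and we let $(a_{k+1},p_{k+1})$ be a point which realizes $\pi(\xi^-)$.

The new intervals have the required lengths, and (a), (b), (d) hold. The inequalities (\ref{heights}) at order $k+1$ follow from (\ref{pigeon}), from $\Lambda=2(T+1)$, and from
$$q_{k+1}-\ell_{k+1}\leq\Lambda r_k+(4H+1+T)r\leq2\Lambda r_k.$$
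The first inequality in (\ref{contrast}) holds by the definition of $\pi$.

It remains to prove the second one. Since $u_{k+1}^+\leq\overline u$, inequality (\ref{old}) gives
$$-\Delta(u_{k+1}^+-u_k^+-\sigma Z)\leq g_{k+1}(u_{k+1}^+,s_{k+1}(\xi^+))\leq\kappa Ar^{-2}{\bf 1}_{\{|y'|<1,\ x_n\leq\pi(\xi^+)\}}.$$
The function in parentheses on the left is nonpositive on $\partial\Omega_{k+1}$. It is therefore below the Newtonian potential of the right hand side. By the choice of $T$, for $x_n\geq q_{k+1}$ we obtain
$$u_{k+1}^+\leq MA_k+\sigma A+\frac A{2K}\leq(M+1)A_k.$$
All the conditions imposed on $N$ were independent of $k$, so the induction is complete. \hfill$\Box$

\bigskip
{\em Proof of Theorem \ref{example}.} By (a), $\gamma_k$ converges uniformly to a Lipschitz function $\gamma$. Also $a_k$ converges to a point $a$, with $|a-a_k|\leq2r_{k+1}$. The set
$$\Omega=\{|x'|<1,\ \gamma(x')<x_n<2\}$$
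is a bounded Lipschitz domain. It is contained in $\Omega_k$, and coincides with $\Omega_k$ where $|x'-a_k|\geq3r_{k+1}$.

Let $s_j$ be the common point of the nested intervals $I_j^k$, $k\geq j$. Define
$$f_k(t)=c_0+\sum_{j=1}^kg_j(t,s_j),\qquad f(t)=c_0+\sum_{j=1}^\infty g_j(t,s_j).$$
The series is locally finite, so $f$ is smooth, positive and nondecreasing. Let $\vartheta=\log K/\log(1/\theta)$; we take $N$ so large that $\vartheta<1/2$. Since $A_jr_j^{-2}=A_j^{1+2/\vartheta}$, the function $f$ is comparable to $(1+t)^p$ with $p=1+2/\vartheta$.

By (b) and (c), $z_k$ is a subsolution for $f_k$ in $\Omega$. It vanishes on $\partial\Omega$ and on an open subset of $\Omega$. The function $u_k^+\geq z_k$ is a supersolution. Proposition \ref{iteration} gives a bounded solution $U_k$ in $\Omega$, with nonlinearity $f_k$, such that
$$z_k\leq U_k\leq u_k^+.$$
Since $U_k>0$, it differs from $z_k$, and so it is stable.

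\medskip
{\em Lower bound.} Let $x_k=(a_k+\frac12c_1r_ke_1,p_k)$. For $N$ large, $x_k\in\Omega$ and $|x_k'-a_{j-1}|\geq c_1r_k/4$ for all $j>k$. By (d) and (e), for all $i\geq k$,
\begin{equation}\label{lower}
U_i(x_k)\geq\frac{A_k}4-6\sum_{j>k}Z_j(x_k)\geq\frac{A_k}4-CA_k\sum_{l\geq1}(K\theta^{3/2})^l\geq\frac{A_k}8,
\end{equation}
provided again that $N$ is large. We now fix $N$, and constants may depend on it.

\medskip
{\em Upper bound.} By (d), and since $|a-a_{j-1}|\leq2r_j$ and $A_j=r_j^{-\vartheta}$,
$$U_k(x)\leq1+C\sum_{j\geq1}r_j^{-\vartheta}\,\omega\Big(\frac{x'-a}{r_j}\Big)\leq C|x'-a|^{-\vartheta}.$$
Therefore
$$\int_\Omega|\nabla U_k|^2=\int_\Omega U_kf_k(U_k)\leq C\int_\Omega|x'-a|^{-2-2\vartheta}\,dx\leq C,$$
because $2+2\vartheta<4\leq n-1$.

\medskip
By Theorem \ref{interior}, a subsequence of $(U_k)$ converges locally uniformly in $\Omega$, and weakly in $H^1_0(\Omega)$, to a function $u$. On each bounded interval $f_k=f$ for large $k$. Hence $u$ is a smooth solution of $-\Delta u=f(u)$ in $\Omega$, and the stability inequality passes to the limit. Finally (\ref{lower}) gives $u(x_k)\geq K^k/8$ for all $k$, so $u$ is unbounded. \hfill$\Box$

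\begin{rema}
For $n\geq10$, (\ref{main}) already fails for the minimal solutions of $-\Delta u=\lambda e^u$ in a ball \cite{JL}. With Theorems \ref{holder} and \ref{example}, this covers every dimension. The Lipschitz constant of the domain in Theorem \ref{example} is large, and we have not tried to estimate it.
\end{rema}

\end{document}
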